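\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\HH}{\mathcal H^2}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\qv}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Matrix time changes and Skorokhod embeddings]{Matrix-valued time changes in the Skorokhod embedding problem and an application to options on several assets}
\author{Claude}
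\date{Autonomous unpublished manuscript}

\begin{abstract}
The theorems of Skorokhod, of Dambis, Dubins and Schwarz, and of Monroe represent centered laws, continuous local martingales and semimartingales on the line as time changes of Brownian motion. All three are false in $\R^d$ for $d\ge2$. We show that all three become true when the clock is an increasing family of matrices $A$, and a path is run on this clock by solving the transport system $du=dA\,\partial_xu$. In particular, every continuous local martingale is a Brownian motion run on its own quadratic covariation. No orthogonality or nondegeneracy is needed and, unlike the representation by stochastic integrals, this one is stable under uniform convergence.

We also give an embedding by ordinary stopping times whose defect is exactly Gaussian. From it we obtain model-independent bounds, of optimal order, on the prices of path-dependent options on several assets in terms of their realized covariance.

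As a by-product, Strassen's invariance principle holds for vector-valued martingales with the exponent $1/4$ of the scalar theory.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $B$ be a Brownian motion in $\R^d$, started at the origin. When $d=1$, three classical theorems describe what can be made from $B$ by a change of time. Every centered law is the law of $B_\tau$ for a uniformly integrable stopping time $\tau$ (Skorokhod \cite{Sk}). Every continuous local martingale $M$ has the form $B_{\qv M}$ (Dambis \cite{Da}, Dubins and Schwarz \cite{DS}). Every semimartingale is, in law, a time change of $B$ (Monroe \cite{Mo}). These facts underlie Strassen's invariance principle \cite{St} and the embedding approach to model-independent finance; see the surveys of Ob{\l}\'oj \cite{Ob} and Hobson \cite{Ho}. For example, Hobson and Klimmek \cite{HK} use them to turn the pricing of a variance swap into an optimization over stopping times, of a kind which they solve with the embeddings of Az\'ema and Yor \cite{AY} and Perkins \cite{Pe}. A general theory of such problems is given by Beiglb\"ock, Cox and Huesmann \cite{BCH}.

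For $d\ge2$ all three theorems fail. Brownian motion does not hit points, and a single clock cannot follow a covariance which changes shape. This is the reason why the method is essentially confined to one asset.

Our aim is to recover the three theorems in every dimension by letting time take matrix values. If $a$ is a scalar clock and $w$ is a path, then the shifted path $u(t,x)=w(a_t+x)$ solves
\begin{equation}\label{eq:pde}
d_tu=da_t\,\partial_xu,\qquad u(0,\cdot)=w .
\end{equation}
This equation still makes sense when $w$ takes values in $\R^d$ and $a$ is a continuous increasing family of symmetric matrices, and it has at most one continuous solution. We put $(w\circ a)_t=u(t,0)$. The operation is deterministic, and linear in $w$. Our first result (Theorem~\ref{thm:main}) is the following.
\begin{quote}
A process $M$ in $\R^d$ is a continuous local martingale with quadratic covariation $A$ if and only if $M=B\circ A$ for a Brownian motion $B$ which has the strong Markov property along $A$.
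\end{quote}
The theorems of Skorokhod and Monroe in $\R^d$ follow (Theorems~\ref{thm:sep} and~\ref{thm:monroe}). The second result (Theorem~\ref{thm:scalar}) says how much can be achieved with ordinary stopping times.
\begin{quote}
Let $T_t$ be the largest eigenvalue of $A_t$. There is a Brownian motion $B$ such that at every finite stopping time $\tau$, given the past, $B_{T_\tau}-M_\tau$ is centered Gaussian with covariance $T_\tau I-A_\tau$.
\end{quote}
Consequently, if $A_t$ stays within $\Delta$ of $tI$ on $[0,1]$, then $M$ stays within a distance of order $\sqrt{\Delta\log(1/\Delta)}$ of a Brownian motion, exactly as on the line.

There have been three approaches to embedding in higher dimensions. The first keeps ordinary stopping times and restricts the target law; see Rost \cite{Ro} and, for optimal embeddings, Ghoussoub, Kim and Palmer \cite{GKP}. The second gives each coordinate its own clock, as in Kiefer \cite{Ki} and in Knight's theorem \cite{Kn} on orthogonal martingales. Knight's theorem is the diagonal case of our first result. The third replaces time changes by stochastic integrals, as in the martingale embeddings of Eldan, Mikulincer and Zhai \cite{EMZ}. This is completely general, but the integrand involves the derivative of $A$. One then loses the property which makes a time change useful, namely that nearby clocks produce nearby paths. We show in Section~\ref{sec:conv} that $B\circ A$ keeps this property.

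The first result may seem to conflict with the work of Monrad and Philipp \cite{MP}, who showed that vector-valued martingales cannot in general be embedded in a Gaussian process in the manner of Strassen. This is still regarded as a basic obstacle in multivariate strong approximation; see Li and Wu \cite[Section~1]{LW}. The explanation is that $(B\circ a)_t$ is not a function of $B$ and the matrix $a_t$ alone. It depends on the order in which the noncommuting increments of $a$ arrive (Example~\ref{ex:rankone}).

Our main tool is the product integral of $A$. Its properties, including the identity \eqref{eq:lagrange}, belong to Potapov's theory \cite{Po} and to the theory of triangular operator models \cite{Br}. A discrete product of the same kind is used to debias adaptive regressions in \cite{DMST}. We combine it with the observation, used by Cocozza and Yor \cite{CY} to prove Knight's theorem, that continuous martingales with deterministic terminal covariations have jointly Gaussian terminal values; see also Kallenberg \cite[Chapter~18]{Ka}. We do not attempt here to find explicit multidimensional versions of the Az\'ema--Yor and Perkins solutions.

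\section{A lookback option on several assets}\label{sec:lookback}

Let $X=(X^1,\dots,X^d)$ be the discounted prices of $d$ assets over $[0,1]$. We suppose that under the pricing measure $X$ is a positive continuous martingale with $X^i_0=1$. Consider a claim on the terminal values and the running maxima, such as the put on the worst maximum,
\begin{equation}\label{eq:put}
\Bigl(K-\min_{i\le d}\,\max_{t\le1}X^i_t\Bigr)^+ .
\end{equation}
If European prices determine the law $\mu$ of $X_1-X_0$, then by Theorem~\ref{thm:main} the calibrated models are exactly the processes $X_0+B\circ A$ with $(B,A)$ a uniformly integrable embedding of $\mu$, in the sense of Section~\ref{sec:general}. So, as for one asset, a search over models is a search over embeddings.

Variance and covariance swaps give information of another kind. Their floating legs are the entries of the realized covariance
\[
Q^{ij}_t=\int_0^t\frac{d\qv{X^i,X^j}_s}{X^i_sX^j_s}.
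\]
If $Q_t=t\Sigma$, then $X$ follows the Black--Scholes model and the price of \eqref{eq:put} is known. How far can the price move if $Q_t$ is only close to $t\Sigma$, and nothing is assumed about the instantaneous volatilities and correlations? For one asset a time change answers this at once. For several assets one may time-change each coordinate, but the resulting Brownian motions need not be jointly Gaussian. We answer the question in Section~\ref{ssec:bounds}.

\section{Preliminaries}\label{sec:prelim}

We work on a probability space with a filtration $(\F_t)$ satisfying the usual conditions. An extension of the space adds independent random variables and leaves the filtration unchanged. Brownian motions and, unless they represent prices, martingales are null at $0$. Brownian motions are not assumed to be adapted to $(\F_t)$. We write $\qv M$ for the matrix $(\qv{M^i,M^j})$, $\|\cdot\|$ for the operator norm and $\|\cdot\|_F$ for the Frobenius norm. The letters $C$ and $c$ denote positive universal constants. For $f\in L^2(\R_+)$ we write $B[f]=\int_0^\infty f\,dB\in\R^d$, and we put $e_\lambda(x)=e^{-\lambda x}$.

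\subsection{Running a path on a matrix clock}

A \emph{clock} is a continuous function $a$ from $\R_+$ to the symmetric $d\times d$ matrices, with $a_0=0$ and with $a_t-a_s$ nonnegative definite for $s\le t$. If $\alpha=\tr a$, then $da=\dot a\,d\alpha$ with $0\le\dot a\le I$. We use \eqref{eq:pde} in integrated form.

\begin{definition}
Let $a$ be a clock and let $w:\R_+\to\R^d$ be continuous. A \emph{shift of $w$ along $a$} is a continuous function $u:\R_+^2\to\R^d$ such that
\begin{equation}\label{eq:shift}
\int_0^x\bigl(u(t,y)-w(y)\bigr)\,dy=\int_0^tda_s\,\bigl(u(s,x)-u(s,0)\bigr),\qquad t,x\ge0.
\end{equation}
When it exists we write $(w\circ a)_t=u(t,0)$.
\end{definition}

\begin{lemma}\label{lem:unique}
There is at most one shift of $w$ along $a$. Moreover, $u(t,x)$ is determined by $a$ on $[0,t]$ and $w$ on $[0,x+\tr a_t]$.
\end{lemma}

\begin{proof}
By linearity it is enough to show that if $w=0$ on $[0,L]$ and \eqref{eq:shift} holds up to time $t$, then $u(t,x)=0$ whenever $x+\alpha_t\le L$. This is clear if $\alpha_t=0$. Otherwise take $0<\delta<L$ and put $v(s,x)=\int_x^{x+\delta}u(s,y)\,dy$. Then $v$ and $v_x$ are continuous and $d_sv=da_s\,v_x$. Let $\phi$ be nonincreasing and $C^1$, positive on $[0,L-\delta)$ and zero afterwards. The energy $J_s=\int_0^\infty|v(s,x)|^2\phi(x+\alpha_s)\,dx$ vanishes at $s=0$, and integration by parts gives
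\[
\frac{dJ_s}{d\alpha_s}=-\phi(\alpha_s)\,v(s,0)^\top\dot a_sv(s,0)+\int_0^\infty\phi'(x+\alpha_s)\,v^\top(I-\dot a_s)v\,dx\le0 .
\]
So $v(s,x)=0$ for $s\le t$ and $x+\alpha_s<L-\delta$. Divide by $\delta$ and let $\delta\downarrow0$. The boundary case follows by continuity, since $u(\cdot,x)$ is constant wherever $\alpha$ is.
\end{proof}

The variation of a clock is controlled by its trace, so \eqref{eq:shift} is preserved under locally uniform convergence of $(w,a,u)$. By Lemma~\ref{lem:unique} and the Lusin--Souslin theorem, $u$ is therefore a Borel function of $(w,a)$, defined on a Borel set.

\begin{example}\label{ex:rankone}
If $a$ is diagonal, then $u^i(t,x)=w^i(a^{ii}_t+x)$. Next suppose that $u$ is known up to time $s$, after which $a_t-a_s=(\alpha_t-\alpha_s)\,pp^\top$ for a unit vector $p$. Then
\begin{equation}\label{eq:rankone}
u(t,x)=u(s,x)+pp^\top\bigl(u(s,x+\alpha_t-\alpha_s)-u(s,x)\bigr).
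\end{equation}
The component along $p$ advances while the others wait. Thus if $w(0)=0$, and the clock runs in direction $p$ for time $s$ and then in direction $q$ for time $r$, the final value of $w\circ a$ is
\[
pp^\top w(s)+qq^\top\bigl[(I-pp^\top)w(r)+pp^\top(w(s+r)-w(s))\bigr].
\]
Unless $p$ and $q$ are parallel or orthogonal, the order of the two steps matters.
\end{example}

\begin{definition}
Let $B$ be a Brownian motion in $\R^d$ and $A$ an adapted random clock. We call $(B,A)$ a \emph{matrix time change} if the shift $u$ of $B$ along $A$ exists almost surely, $B\circ A$ is adapted, and for each finite stopping time $\tau$ the process $u(\tau,\cdot)-u(\tau,0)$ is a Brownian motion independent of $\F_\tau$.
\end{definition}

When $A=TI$ for a continuous increasing family $T$ of stopping times of $B$, the last requirement is the usual strong Markov property.

\subsection{The product integral}

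For a clock $a$ and $\lambda\in\mathbb C$, let $\Pi_t(\lambda)$ be the solution of
\[
\Pi_t(\lambda)=I-\lambda\int_0^t\Pi_s(\lambda)\,da_s .
\]
It is entire in $\lambda$ and invertible, with $d\Pi^{-1}=\lambda\,da\,\Pi^{-1}$. By equicontinuity and uniqueness it depends continuously on $a$, for locally uniform convergence. The product rule gives
\begin{equation}\label{eq:lagrange}
(\lambda+\kappa)\int_0^t\Pi_s(\lambda)\,da_s\,\Pi_s(\kappa)^\top=I-\Pi_t(\lambda)\Pi_t(\kappa)^\top .
\end{equation}
Taking $\kappa=\bar\lambda$, we see that $\Pi_t(\lambda)$ is a contraction for $\Re\lambda\ge0$ and is unitary for $\Re\lambda=0$.

\subsection{Completion and interpolation}

Let $H=L^2(\R_+;\R^d)$, with norm $\|\cdot\|_2$, and let $\HH$ be the Hilbert space of real continuous martingales bounded in $L^2$. The first lemma applies a familiar device, that of making up missing variance with independent noise, to a whole family of martingales.

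\begin{lemma}\label{lem:complete}
Let $Z:H\to\HH$ be linear, and suppose that $\qv{Z(f)}_\infty\le\|f\|_2^2$ almost surely for each $f$. Then on an extension there is a Brownian motion $B$ such that, for each $f\in H$ and each stopping time $\tau\le\infty$,
\begin{equation}\label{eq:complete}
\E\Bigl[\exp\Bigl(i\int_0^\infty f\cdot dB\Bigr)\Bigm|\F_\tau\Bigr]=\exp\Bigl(iZ_\tau(f)-\tfrac12\bigl(\|f\|_2^2-\qv{Z(f)}_\tau\bigr)\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
Let $(f_k)$ be an orthonormal basis of $H$. The hypothesis, applied to rational combinations, shows that $K_{jk}=\delta_{jk}-\qv{Z(f_j),Z(f_k)}_\infty$ is almost surely nonnegative definite. On an extension take $(G_k)$ which, given $\F_\infty$, is centered Gaussian with covariance $K$, and set $\xi_k=Z_\infty(f_k)+G_k$. For a finite sum $f=\sum c_kf_k$,
\[
\E\bigl[e^{i\sum c_k\xi_k}\bigm|\F_\infty\bigr]=\exp\bigl(iZ_\infty(f)+\tfrac12\qv{Z(f)}_\infty-\tfrac12\|f\|_2^2\bigr).
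\]
This is the terminal value of a bounded exponential martingale. Taking expectations shows that the $\xi_k$ are independent standard normal variables, so there is a Brownian motion with $\int f_k\cdot dB=\xi_k$. Optional stopping gives \eqref{eq:complete} for finite sums, and both sides are continuous in probability as functions of $f$.
\end{proof}

The second lemma is well known; compare \cite{MS}.

\begin{lemma}\label{lem:interp}
Let $(\zeta_k)_{k\ge0}$ be random vectors, and let $S_k\in\R^d$ be a subvector of $\zeta_k$ such that $S$ is a martingale in the filtration of $\zeta$. Then some filtered space carries an adapted copy of $\zeta$ and a continuous martingale $L$ such that $L_k=S_k$, and $\zeta_{k+1}$ is conditionally independent of $\F_k$ given $\zeta_0,\dots,\zeta_k$.
\end{lemma}

\begin{proof}
Take a real Brownian motion $W$ independent of $\zeta_0$, and realize $\zeta_{k+1}$ as a Borel function of $\zeta_0,\dots,\zeta_k$ and $W_{k+1}-W_k$. In the filtration generated by $\zeta_0$ and $W$ all martingales are continuous. Put $L_t=\E[S_{k+1}|\F_t]$ on $[k,k+1]$.
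\end{proof}

\section{Continuous martingales as time changes}\label{sec:main}

From now on $\Pi$ denotes the product integral of the random clock $A$.

\begin{theorem}\label{thm:main}
\leavevmode
\begin{enumerate}
\item[(i)] Let $M$ be a continuous local martingale in $\R^d$ and let $A=\qv M$. Then on an extension there is a Brownian motion $B$ such that $(B,A)$ is a matrix time change and $M=B\circ A$.
\item[(ii)] Conversely, if $(B,A)$ is a matrix time change, then $M=B\circ A$ is a continuous local martingale and $\qv M=A$.
\item[(iii)] The conditional law of $B$ given $\F_\infty$ is determined by $M$. If
\begin{equation}\label{eq:exhaust}
\lim_{t\to\infty}\Pi_t(\lambda)=0\quad\text{almost surely, for each }\lambda>0,
\end{equation}
then no extension is needed, and $B$ is the function of $M$ given by
\[
\int_0^\infty e^{-\lambda x}\,dB_x=\int_0^\infty\Pi_t(\lambda)\,dM_t,\qquad\lambda>0.
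\]
\end{enumerate}
\end{theorem}

\begin{remark}
By Example~\ref{ex:rankone}, part (i) is the Dambis--Dubins--Schwarz theorem when $d=1$ and Knight's theorem when $A$ is diagonal. In those cases \eqref{eq:exhaust} is the usual condition $A^{ii}_\infty=\infty$. It also holds for any uniformly elliptic $M$.
\end{remark}

\begin{remark}\label{rem:normal}
The process $t+\tr A_t$ is continuous, adapted and strictly increasing. Using it as the time parameter preserves stopping times, their $\sigma$-fields and equation \eqref{eq:shift}. For the rest of this section we may therefore assume that $\tr A_t-\tr A_s\le t-s$ for $s\le t$.
\end{remark}

The idea is to construct first the Laplace transform in $x$ of the unused part of the Brownian path. We put
\[
Z^\lambda_t=\int_0^t\Pi_s(\lambda)\,dM_s,\qquad\lambda>0 .
\]

\begin{lemma}\label{lem:laplace}
Let $M$ be a continuous local martingale. On an extension there is a Brownian motion $B$ for which the continuous processes $Y^\lambda_t=\Pi_t(\lambda)^{-1}(B[e_\lambda]-Z^\lambda_t)$ have the following properties. For each finite stopping time $\tau$, the family $(Y^\lambda_\tau)_{\lambda>0}$ is independent of $\F_\tau$ and has the law of $(B[e_\lambda])_{\lambda>0}$. Further,
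\begin{equation}\label{eq:Y}
Y^\lambda_t+M_t=Y^\lambda_0+\lambda\int_0^tdA_s\,Y^\lambda_s .
\end{equation}
\end{lemma}

\begin{proof}
For a finite sum $f=\sum_je_{\lambda_j}\theta_j$ with $\theta_j\in\R^d$, put $Z(f)=\sum_j\theta_j\cdot Z^{\lambda_j}$. Since $\int e_\lambda e_\kappa=1/(\lambda+\kappa)$, the identity \eqref{eq:lagrange} gives
\[
\qv{Z(f)}_t=\|f\|_2^2-\Bigl\|\sum_je_{\lambda_j}\Pi_t(\lambda_j)^\top\theta_j\Bigr\|_2^2\le\|f\|_2^2 .
\]
Such sums are dense in $H$. So $Z$ extends by continuity to a map satisfying the hypothesis of Lemma~\ref{lem:complete}, and we take $B$ from that lemma. By \eqref{eq:complete} and \eqref{eq:lagrange}, given $\F_\tau$ the vectors $B[e_\lambda]-Z^\lambda_\tau$ are jointly centered Gaussian with covariances $\Pi_\tau(\lambda)\Pi_\tau(\kappa)^\top/(\lambda+\kappa)$. Hence, given $\F_\tau$, the vectors $Y^\lambda_\tau$ are centered Gaussian with the deterministic covariances $I/(\lambda+\kappa)$. Finally, \eqref{eq:Y} follows from $d\Pi^{-1}=\lambda\,dA\,\Pi^{-1}$ and integration by parts in $\Pi^{-1}Z^\lambda$.
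\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Take $B$ from Lemma~\ref{lem:laplace}. For a scalar sum $f=\sum c_je_{\lambda_j}$ put $Y_t[f]=\sum c_jY^{\lambda_j}_t$. This has law $N(0,\|f\|_2^2I)$, so for fixed $t$ the definition extends to all $f\in L^2(\R_+)$. Define
\[
u(t,x)=M_t+Y_t[1_{[0,x]}].
\]

We first show that $u$ has a continuous version. Let $\gamma_p$ be the $L^p$ norm of a standard Gaussian vector in $\R^d$. For sums of exponentials, \eqref{eq:Y} says that
\[
Y_t[f]-Y_s[f]+f(0)(M_t-M_s)=-\int_s^tdA_r\,Y_r[f'] .
\]
By Remark~\ref{rem:normal} and Minkowski's inequality,
\begin{equation}\label{eq:H1}
\bigl\|Y_t[f]-Y_s[f]+f(0)(M_t-M_s)\bigr\|_{L^p}\le\gamma_p(t-s)\|f'\|_2 .
\end{equation}
Sums of exponentials are dense in the Sobolev space $H^1(\R_+)$. Indeed, if $g$ is orthogonal to every $e_\lambda$ in that space, its Laplace transform satisfies $(1-\lambda^2)\hat g(\lambda)=-\lambda g(0)$; putting $\lambda=1$ gives $g(0)=0$, and then $g=0$. So \eqref{eq:H1} holds on $H^1(\R_+)$.

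Put $\delta=t-s>0$, and let $f$ equal $1$ on $[0,x]$, decrease linearly on $[x,x+\delta]$ and vanish from there on. Then $\|f'\|_2=\delta^{-1/2}$ and $\|f-1_{[0,x]}\|_2\le\delta^{1/2}$. We obtain
\begin{equation}\label{eq:kolm}
\|u(t,x)-u(s,y)\|_{L^p}\le\gamma_p\bigl(3|t-s|^{1/2}+|x-y|^{1/2}\bigr),\qquad p\ge1 .
\end{equation}
By Kolmogorov's criterion $u$ has a continuous version, and then $u(0,\cdot)=B$ and $u(\cdot,0)=M$. The criterion also bounds the expected oscillation of $u$ uniformly over unit squares. Hence $\int_0^\infty e^{-\lambda x}\sup_{s\le t}|u(s,x)|\,dx$ is almost surely finite for all $t$ and all $\lambda>0$.

Since $e_\lambda=\lambda\int_0^\infty e^{-\lambda x}1_{[0,x]}\,dx$ in $L^2(\R_+)$, we have
\begin{equation}\label{eq:Yu}
Y^\lambda_t=\lambda\int_0^\infty e^{-\lambda x}\bigl(u(t,x)-M_t\bigr)\,dx
\end{equation}
almost surely. By continuity this holds for all $t$ and all rational $\lambda>0$ simultaneously. The Laplace transforms in $x$ of the two sides of \eqref{eq:shift} are therefore
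\[
\lambda^{-2}\bigl(Y^\lambda_t+M_t-Y^\lambda_0\bigr)\qquad\text{and}\qquad\lambda^{-1}\int_0^tdA_s\,Y^\lambda_s .
\]
They agree by \eqref{eq:Y}, so $u$ is the shift of $B$ along $A$. Finally, a continuous path is a Borel function of its Laplace transform at the positive rationals. By \eqref{eq:Yu} and Lemma~\ref{lem:laplace}, $u(\tau,\cdot)-M_\tau$ is thus a Brownian motion independent of $\F_\tau$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii) and (iii)]
This time we take \eqref{eq:Yu} as the definition of $Y^\lambda_t$. For fixed $t$ it has law $N(0,I/2\lambda)$ and is independent of $\F_t$, and $Y^\lambda_0=B[e_\lambda]$. Remark~\ref{rem:normal} and Fubini's theorem allow us to take Laplace transforms in \eqref{eq:shift}, which gives \eqref{eq:Y} almost surely for each $t$. So $Y^\lambda$ has a continuous modification, and this satisfies \eqref{eq:Y} identically.

Write $\Pi=\Pi(\lambda)$. The process $Y^\lambda+M$ has finite variation, and $d\bigl(\Pi(Y^\lambda+M)\bigr)=(d\Pi)M$. Therefore
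\begin{equation}\label{eq:split}
B[e_\lambda]=Z^\lambda_t+\Pi_tY^\lambda_t,\qquad\text{where now}\qquad Z^\lambda_t=\Pi_tM_t-\int_0^t(d\Pi_s)M_s .
\end{equation}
The process $Z^\lambda$ is continuous and adapted, and $\Pi_t$ is an $\F_t$-measurable contraction. Conditioning on $\F_t$, we find
\[
\E\bigl[B[e_\lambda]\bigm|\F_t\bigr]=Z^\lambda_t,\qquad\E\bigl[B[e_\lambda]B[e_\lambda]^\top\bigm|\F_t\bigr]=Z^\lambda_t(Z^\lambda_t)^\top+\frac{\Pi_t\Pi_t^\top}{2\lambda}.
\]
So $Z^\lambda$ is a martingale, and by \eqref{eq:lagrange},
\[
\qv{Z^\lambda}=\frac{I-\Pi\Pi^\top}{2\lambda}=\int\Pi\,dA\,\Pi^\top .
\]
By \eqref{eq:split}, $M=\Pi^{-1}(Z^\lambda+\int(d\Pi)M)$ is a semimartingale and $dZ^\lambda=\Pi\,dM$. Hence $M=\int\Pi^{-1}dZ^\lambda$ is a local martingale with $\qv M=A$. This proves (ii), and shows that the two definitions of $Z^\lambda$ agree.

For each $t$, \eqref{eq:split} expresses the conditional law of $(B[e_\lambda])_{\lambda>0}$, and hence of $B$, given $\F_t$ in terms of $M$. Letting $t\to\infty$ gives the first assertion of (iii). Under \eqref{eq:exhaust}, $\Pi_tY^\lambda_t\to0$ in probability, which gives the second.
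\end{proof}

\section{Convergence of clocks and convergence of embeddings}\label{sec:conv}

In this section convergence of processes means locally uniform convergence in probability.

\begin{theorem}\label{thm:conv}
Let $(B^n,A^n)$ and $(B,A)$ be matrix time changes on one probability space, each relative to its own filtration. Put $M^n=B^n\circ A^n$ and $M=B\circ A$, and suppose that $A^n\to A$.
\begin{enumerate}
\item[(i)] If $B^n\to B$, then $M^n\to M$.
\item[(ii)] If $M^n\to M$ and $A$ satisfies \eqref{eq:exhaust}, then $B^n\to B$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) The shifts have the form $u^n(t,x)=\tilde u^n(t+\tr A^n_t,x)$, where by Theorem~\ref{thm:main}(iii) each $\tilde u^n$ satisfies \eqref{eq:kolm}. So the $u^n$ are tight. Every limit in law of $(A^n,B^n,u^n,A,B,u)$ has the form $(a,w,v,a,w,v')$, where $v$ and $v'$ are both shifts of $w$ along $a$. By Lemma~\ref{lem:unique}, $v=v'$. Hence $u^n\to u$.

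(ii) By \eqref{eq:split},
\[
B^n[e_\lambda]-B[e_\lambda]=(Z^{n,\lambda}_t-Z^\lambda_t)+\Pi^n_tY^{n,\lambda}_t-\Pi_tY^\lambda_t .
\]
For fixed $t$ we have $\Pi^n_t\to\Pi_t$, and $Z^{n,\lambda}_t\to Z^\lambda_t$ by the pathwise formula in \eqref{eq:split}. The vectors $Y^{n,\lambda}_t$ and $Y^\lambda_t$ all have law $N(0,I/2\lambda)$. Letting first $n$ and then $t$ tend to infinity, we find that $B^n[e_\lambda]\to B[e_\lambda]$ in probability. By density the same is true for $1_{[0,x]}$ in place of $e_\lambda$. Tightness makes the convergence locally uniform.
\end{proof}

\begin{remark}
Theorem~\ref{thm:main}, applied to Gaussian martingales, shows that $B\circ a$ exists for every deterministic clock. Every clock is a limit of clocks which run in one direction at a time: split its increments over a fine grid into eigendirections. So $B\circ a$ is the only continuous extension of the elementary rule \eqref{eq:rankone}.
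\end{remark}

\begin{example}
The representation by stochastic integrals has no such stability. Let $b_n(0)=0$, let $b_n'$ alternate between $1/2$ and $3/2$ on intervals of length $1/n$, and put $A^n_t=\operatorname{diag}(b_n(t),2t-b_n(t))$. Then $M^n=B\circ A^n\to B$. The driving Brownian motion of $M^n$ is $W^n=\int(dA^n/dt)^{-1/2}dM^n$. In $L^2$, $W^n_1$ converges weakly to $\rho B_1$ with $\rho=(\sqrt{1/2}+\sqrt{3/2})/2<1$. So it does not converge in probability.
\end{example}

On the line, the quantitative form of stability is Wald's identity $\E|B_\tau-B_s|^2=\E|\tau-s|$. It has an exact counterpart.

\begin{proposition}\label{prop:wald}
Let $(B,A)$ be a matrix time change and let $M=B\circ A$. If $\tau$ is a finite stopping time with $\E\tr A_\tau<\infty$, then for $s\ge0$,
\[
\E|M_\tau-B_s|^2=\frac1{2\pi}\int_\R\E\bigl\|\Pi_\tau(i\xi)-e^{-i\xi s}I\bigr\|_F^2\,\frac{d\xi}{\xi^2}.
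\]
\end{proposition}

\begin{proof}
The function $F(\lambda)=\E\tr(I-\Pi_\tau(\lambda))$ is bounded and continuous on $\Re\lambda\ge0$, and analytic inside. By unitarity, $2\Re F(i\xi)=\E\|I-\Pi_\tau(i\xi)\|_F^2$. For $\lambda>0$, Poisson's formula gives
\[
\E\tr\int_0^\tau\Pi_t(\lambda)\,dA_t=\frac{F(\lambda)}\lambda=\frac1\pi\int_\R\frac{\Re F(i\xi)}{\lambda^2+\xi^2}\,d\xi .
\]
Letting $\lambda\downarrow0$, we get $\E|M_\tau|^2=(2\pi)^{-1}\int\E\|I-\Pi_\tau(i\xi)\|_F^2\,\xi^{-2}d\xi$.

Next let $k\in L^2(\R_+)$ represent the functional $f\mapsto\E[M_\tau\cdot B[f]]$. Its Laplace transform is $\E[M_\tau\cdot Z^\lambda_\tau]=F(\lambda)/\lambda$, so its Fourier transform is $F(i\xi)/i\xi$. By Plancherel's theorem,
\[
\E[M_\tau\cdot B_s]=\frac1{2\pi}\int_\R F(i\xi)\,\overline{(1-e^{-i\xi s})}\,\frac{d\xi}{\xi^2},\qquad
\E|B_s|^2=\frac d{2\pi}\int_\R|1-e^{-i\xi s}|^2\frac{d\xi}{\xi^2}.
\]
Now expand $\|(I-\Pi_\tau(i\xi))-(1-e^{-i\xi s})I\|_F^2$.
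\end{proof}

It follows that the embedding has the same accuracy, $n^{1/4}$, as Skorokhod's embedding of a random walk on the line.

\begin{corollary}
Let $(S_n)$ be a martingale in $\R^d$ whose differences $D_n$ have conditional covariance $I$ and satisfy $\E|D_n|^4\le m$. Then a copy of $S$ can be written as $S_n=(B\circ A)_n$ for a matrix time change $(B,A)$ such that $\E|S_n-B_n|^2\le Cd\sqrt{mn}$ for all $n$.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{lem:interp} and Theorem~\ref{thm:main}. Then $\E[A_k-A_{k-1}|\F_{k-1}]=I$. By the Burkholder--Davis--Gundy and Doob inequalities, $\eta_k=1+\tr(A_k-A_{k-1})$ satisfies $\E\eta_k^2\le Cm$. The unitary matrices $U_t=e^{i\xi t}\Pi_t(i\xi)$ solve $dU=-i\xi U(dA-I\,dt)$, and so
\[
\|U_k-U_{k-1}+i\xi U_{k-1}(A_k-A_{k-1}-I)\|\le\xi^2\eta_k^2 .
\]
Summing and taking expectations gives $\|\E U_n-I\|\le Cmn\xi^2$. Hence
\[
\E\|U_n-I\|_F^2=2\Re\tr(I-\E U_n)\le2d\min(2,Cmn\xi^2),
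\]
and we conclude by Proposition~\ref{prop:wald}.
\end{proof}

\section{General centered laws and semimartingales}\label{sec:general}

A matrix time change $(B,A)$ is an \emph{embedding} of $\mu$ if $A$ is constant after time $1$ and $(B\circ A)_1$ has law $\mu$. It is \emph{uniformly integrable} if $B\circ A$ is.

\begin{theorem}\label{thm:sep}
Every centered probability measure $\mu$ on $\R^d$ has a uniformly integrable embedding in which $A$ is a Borel function of $B$. If $\mu$ has a second moment, then $\E A_1$ is the covariance matrix of $\mu$.
\end{theorem}

\begin{proof}
We follow Dubins \cite{Du}, taking the coordinates in turn. Start from the trivial partition of $\R^d$. At step $k\ge0$ let $i\equiv k\pmod d$, and split each cell by the sets $\{x^i>m^i\}$ and $\{x^i\le m^i\}$, where $m$ is the barycenter of $\mu$ on the cell. Discard cells of mass zero. Let $X$ have law $\mu$, and let $X_k$ be its conditional mean given the partition before step $k$. The sign of $X^i-X^i_k$ is known after step $k$, so
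\[
\E|X^i-X^i_k|=\E|X^i_{k+1}-X^i_k| .
\]
The martingale $(X_k)$ converges in $L^1$, so the right side tends to zero. Thus its limit is $X$.

Put $t_k=1-2^{-k}$, and fix increasing homeomorphisms $\phi_k:[t_k,t_{k+1})\to\R_+$ and independent real Brownian motions $W^k$. At time $t_k$ we are in a cell $\mathcal C_k$, and $M_{t_k}$ is its barycenter. If $\mathcal C_k$ is not split, $M$ stays constant until $t_{k+1}$. Otherwise $M_{t_k}$ lies on the segment joining the barycenters of the two parts. Let $p_k$ be a unit vector along this segment, and put
\[
M_t=M_{t_k}+p_kW^k(\phi_k(t)\wedge h_k),\qquad t_k\le t<t_{k+1},
\]
where $h_k$ is the time at which $M_{t_k}+p_kW^k$ first reaches an endpoint. The endpoint reached determines $\mathcal C_{k+1}$. Then $(M_{t_k})$ has the law of $(X_k)$. So $M$ is a uniformly integrable continuous martingale on $[0,1)$ whose limit has law $\mu$. We keep it constant after time $1$, and take $(B,A)$ from Theorem~\ref{thm:main}.

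Suppose inductively that $\mathcal C_k$ and $A|_{[0,t_k]}$ are functions of $B$. Then so are $p_k$ and $u(t_k,\cdot)$. By \eqref{eq:rankone},
\[
W^k(x)=p_k\cdot\bigl(u(t_k,x)-u(t_k,0)\bigr),\qquad x\le h_k .
\]
So $h_k$ is an exit time of the process on the right. Therefore $\mathcal C_{k+1}$ and $A_t=A_{t_k}+(\phi_k(t)\wedge h_k)p_kp_k^\top$ are functions of $B$, which completes the induction. If $\mu$ has a second moment, then $M$ is bounded in $L^2$ and $\E A_1=\E M_1M_1^\top$.
\end{proof}

\begin{theorem}\label{thm:monroe}
A c\`adl\`ag process $X$ in $\R^d$, null at $0$, has the law of a semimartingale if and only if it has the law of $((B\circ A)_{T_t})_{t\ge0}$ for some matrix time change $(B,A)$ and some right-continuous increasing family $T$ of finite stopping times.
\end{theorem}

\begin{proof}
A finite time change of a local martingale is a semimartingale. By Theorem~\ref{thm:main} it remains to show that a semimartingale $X$ is, in law, a time change of a continuous local martingale. As in Monroe \cite{Mo}, we discretize and pass to the limit.

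Write $X=N+V$, where $N$ is a local martingale with jumps bounded by $1$ and $V$ has finite variation. Fix $n$, put $\sigma_0=0$, and let $\sigma_{k+1}$ be the first time after $\sigma_k$ at which $t\in2^{-n}\N$ or $|N_t-N_{\sigma_k}|>1$. Then $\sigma_k\to\infty$, and $(N_{\sigma_k})$ is a martingale with increments bounded by $2$. Apply Lemma~\ref{lem:interp} to $\zeta_k=(\sigma_k,N_{\sigma_k},V_{\sigma_k})$. This gives a continuous martingale $L$ with $L_k=N_{\sigma_k}$, and $|L_t-L_k|\le2$ on $[k,k+1]$.

At each integer time $k\ge1$, interrupt $L$ and run an independent linear Brownian motion in the direction of $V_{\sigma_k}-V_{\sigma_{k-1}}$ until it has been displaced by that vector. Concatenating the increments gives a continuous local martingale $M^n$, which equals $X_{\sigma_k}$ at the end of the $k$th interruption.

For $q\in2^{-n}\N$ let $\nu$ be the index with $\sigma_\nu=q$, and let $T^n_q$ be the value of $\tr\qv{M^n}$ at the end of the $\nu$th interruption. It is the sum of two terms, each of which is tight in $n$. The first is $\tr\qv L_\nu$, and
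\[
\Prob(\tr\qv L_\nu>K)\le\Prob\Bigl(\sup_{s\le q}|N_s|\ge r-2\Bigr)+\frac{r^2}K .
\]
The second is the total length of the interruptions. Given $\zeta$, it has the law of the Brownian passage time to the level $\sum_{k\le\nu}|V_{\sigma_k}-V_{\sigma_{k-1}}|$, and this level is dominated in law by the variation of $V$ on $[0,q]$.

Now parametrize $M^n$ by the trace of its quadratic covariation, keeping it constant once this is exhausted. The $M^n$ are then tight continuous martingales with $\E|M^n_s|^2\le s$, and the $T^n_q$ are stopping times. Along a subsequence, $(M^n,(T^n_q)_q)$ converges in law to some $(M,(T_q)_q)$, where $q$ ranges over the dyadic rationals. By continuity, $(M_{T_q})_q$ has the law of $(X_q)_q$. By uniform integrability, $M$ is a martingale in the filtration generated by the processes $M_s$ and $T_q\wedge s$, and so also in its usual augmentation. The variables $\inf_{q>t}T_q$ are stopping times of the latter. By right-continuity they form the required family.
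\end{proof}

\section{Embeddings with a scalar clock}\label{sec:scalar}

The distance in Proposition~\ref{prop:wald} depends on the whole history of the clock. If we allow a defect in the embedding, we can make the defect depend on the present value of the clock alone.

\begin{theorem}\label{thm:scalar}
Let $M$ be a continuous local martingale in $\R^d$, let $A=\qv M$, and let $T_t$ be the largest eigenvalue of $A_t$. On an extension there is a process $B$ with the following properties.
\begin{enumerate}
\item[(i)] $B$ is a Brownian motion in a filtration for which every $T_t$ is a stopping time.
\item[(ii)] For each finite stopping time $\tau$, the conditional law of $B_{T_\tau}-M_\tau$ given $\F_\tau$ is $N(0,T_\tau I-A_\tau)$.
\end{enumerate}
\end{theorem}

\begin{remark}
No smaller $T$ can satisfy (ii), because a covariance is nonnegative definite. Whenever $A_\tau$ is a multiple of the identity we have $M_\tau=B_{T_\tau}$ exactly, however anisotropic $M$ has been before.

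At a single time, adding Gaussian noise to reach a prescribed covariance is a standard step; see, for example, \cite{CMU,FKS}. Here one Brownian motion serves at all times, so the added noise does not accumulate. In effect $M$ is made into a Kalman filter of $B_T$, much as the price is a filter of the insider's signal in Back and Pedersen \cite{BP}.
\end{remark}

Note that $T$ is continuous and increasing, and put $\rho_v=\inf\{t:T_t>v\}$.

\begin{lemma}\label{lem:filter}
There is a linear map $Z:H\to\HH$ such that $\qv{Z(f)}_\infty\le\|f\|_2^2$ almost surely, and such that if $f$ equals a constant $\theta$ on $[0,v]$, then $Z(f)=\theta\cdot M$ on $[0,\rho_v]$.
\end{lemma}

\begin{proof}
Fix $\varepsilon>0$ and put $R_t=(T_t+\varepsilon)I-A_t\ge\varepsilon I$. For $f\in H$ write $\tilde f_t=f(T_t+\varepsilon)$, and let $g$ be the continuous adapted solution of the linear equation
\[
g_t=\frac1\varepsilon\int_0^\varepsilon f(x)\,dx+\int_0^tR_s^{-1}(\tilde f_s-g_s)\,dT_s .
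\]
Then
\[
d(g^\top Rg)=2g\cdot(\tilde f-g)\,dT+|g|^2dT-g^\top dA\,g=\bigl(|\tilde f|^2-|\tilde f-g|^2\bigr)dT-g^\top dA\,g .
\]
Since $R\ge0$, it follows that
\[
\int_0^\infty g^\top dA\,g\le\varepsilon|g_0|^2+\int_\varepsilon^\infty|f(x)|^2dx\le\|f\|_2^2 .
\]
So $Z^\varepsilon(f)=\int g\cdot dM$ is linear in $f$ and has the first property. If $f=\theta$ on $[0,v+\varepsilon]$, then $g=\theta$ on $[0,\rho_v]$.

The maps $Z^\varepsilon$ are contractions from the separable space $H$ into $\HH$. Along some sequence $\varepsilon\downarrow0$, therefore, $Z^\varepsilon(f)$ converges weakly to a limit $Z(f)$ for every $f$. The set $\{N\in\HH:\qv N_\infty\le\|f\|_2^2\text{ a.s.}\}$ is convex and closed, hence weakly closed. So $Z$ has the first property.

Stopping at $\rho_v$ is a bounded linear operator on $\HH$. Hence $Z(f)=\theta\cdot M$ on $[0,\rho_v]$ whenever $f=\theta$ on $[0,v']$ for some $v'>v$. If $f=\theta$ only on $[0,v]$, change $f$ to $\theta$ on $[v,v']$ and let $v'\downarrow v$.
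\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:scalar}]
Apply Lemma~\ref{lem:complete} to the map of Lemma~\ref{lem:filter}.

For (i), let $\mathcal G_v=\F_{\rho_v}\vee\sigma(B_x:x\le v)$. Then $\{T_t\le v\}=\{t\le\rho_v\}\in\mathcal G_v$. Suppose that $f$ vanishes on $[0,v]$ and that $h$ is supported there. Then $Z(f)=0$ on $[0,\rho_v]$, and \eqref{eq:complete} gives
\[
\E\bigl[e^{i\int(f+h)\cdot dB}\bigm|\F_{\rho_v}\bigr]=e^{-\|f\|_2^2/2}\,\E\bigl[e^{i\int h\cdot dB}\bigm|\F_{\rho_v}\bigr].
\]
So the increments of $B$ after $v$ are independent of $\mathcal G_v$.

For (ii), take $f=\theta1_{[0,v]}$ in \eqref{eq:complete}. On the event $\{T_\tau\le v\}$ we get
\[
\E\bigl[e^{i\theta\cdot B_v}\bigm|\F_\tau\bigr]=\exp\bigl(i\theta\cdot M_\tau-\tfrac12\theta^\top(vI-A_\tau)\theta\bigr).
\]
The same then holds with $v$ replaced by the $\F_\tau$-measurable variable $2^{-n}\lceil2^nT_\tau\rceil$. Let $n\to\infty$.
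\end{proof}

We deduce a quantitative form of L\'evy's characterization of Brownian motion. Its constants do not depend on the dimension.

\begin{corollary}\label{cor:levy}
Let $\Theta$ be a set of $N$ unit vectors. Put $\ell(h)=\log(2N)+|\log h|$ and $\Delta=\sup_{t\le1}\|A_t-tI\|$. For the Brownian motion of Theorem~\ref{thm:scalar},
\[
\max_{\theta\in\Theta}\,\sup_{t\le1}|\theta\cdot(M_t-B_t)|\le\Gamma\sqrt{\Delta\,\ell(\Delta)},
\]
where $\E e^{c\Gamma^2}\le2$, and the right side is read as $0$ when $\Delta=0$.
\end{corollary}

\begin{proof}
On a further extension write $\theta\cdot M_t=\beta^\theta(\theta^\top A_t\theta)$, where $\beta^\theta$ is a real Brownian motion. For $h=2^j$ with $j\in\mathbb Z$, for each multiple $t$ of $h$ in $[0,1]$, and for $\theta\in\Theta$, consider the three variables
\[
\frac{|\theta\cdot(B_{T_t}-M_t)|}{(T_t-\theta^\top A_t\theta)^{1/2}},\qquad
\sup_{|v-t|\le2h}\frac{|\theta\cdot(B_v-B_t)|}{\sqrt h},\qquad
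\sup_{|v-t|\le2h}\frac{|\beta^\theta_v-\beta^\theta_t|}{\sqrt h},
\]
where $v\ge0$ and $0/0=0$. Each exceeds $r$ with probability at most $4e^{-r^2/4}$; for the first this follows from Theorem~\ref{thm:scalar}(ii). At scale $h$ there are at most $3N(1+1/h)\le3e^{\ell(h)}$ of them. Divide each by $\sqrt{\ell(h)}$, and let $\Gamma_0$ be the supremum over all of them and all scales. Since $\ell(2^j)\ge(1+|j|)\log2$, for $r\ge4$ we have
\[
\Prob(\Gamma_0>r)\le12\sum_{j\in\mathbb Z}2^{-(1+|j|)(r^2/4-1)}\le Ce^{-cr^2}.
\]

Fix $\omega$ and a dyadic $h\ge\Delta$. Given $s\in[0,1]$, let $t$ be the multiple of $h$ with $t\le s<t+h$. The numbers $s$, $T_t$, $\theta^\top A_s\theta$ and $\theta^\top A_t\theta$ all lie within $2h$ of $t$, and $T_t-\theta^\top A_t\theta\le2h$. Writing
\[
M_s-B_s=(M_s-M_t)+(M_t-B_{T_t})+(B_{T_t}-B_s),
\]
we get $|\theta\cdot(M_s-B_s)|\le6\Gamma_0\sqrt{h\ell(h)}$. If $\Delta>0$, choose $h<2\Delta$, so that $h\ell(h)\le4\Delta\ell(\Delta)$. If $\Delta=0$, let $h\downarrow0$. The result holds with $\Gamma=12\Gamma_0$.
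\end{proof}

\section{An application and an extension}

\subsection{Bounds in terms of realized covariance}\label{ssec:bounds}

We can now answer the question of Section~\ref{sec:lookback}. Fix a positive definite matrix $\Sigma$, let $\sigma^2=\max_i\Sigma_{ii}$, and let $X^\Sigma$ denote the Black--Scholes model with covariance $\Sigma$. Put
\[
\Delta=\sup_{t\le1}\bigl\|\Sigma^{-1/2}Q_t\Sigma^{-1/2}-tI\bigr\|,\qquad\ell(h)=\log(2d)+|\log h| .
\]

\begin{theorem}\label{thm:price}
Suppose that $|\Phi(x)-\Phi(y)|\le\max_i\sup_{t\le1}|x^i_t-y^i_t|$ for all continuous paths $x$ and $y$. Then in every model with $\E[\Delta\ell(\Delta)]<\infty$,
\[
\bigl|\E\Phi(\log X)-\E\Phi(\log X^\Sigma)\bigr|\le C\sigma\sqrt{\E[\Delta\,\ell(\Delta)]}+\frac{\sigma^2}2\,\E\Delta .
\]
Conversely, let $\Sigma=I$. For every $d$ and every $\varepsilon\in(0,1]$ there are such a $\Phi$ and a model with $\Delta=\varepsilon$ for which the left side is at least $c\sqrt{\varepsilon\ell(\varepsilon)}$.
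\end{theorem}

The claim \eqref{eq:put}, divided by $K$, satisfies the hypothesis. So do Asian and lookback puts on a basket with positive weights, divided by their strikes. The bound involves only the prices of two claims on realized covariance.

\begin{proof}
Write $\log X^i=L^i-Q^{ii}/2$, where $L$ is a continuous local martingale with $\qv L=Q$. Apply Corollary~\ref{cor:levy} to $M=\Sigma^{-1/2}L$, taking for $\Theta$ the normalized rows of $\Sigma^{1/2}$. Realize $\log X^{\Sigma,i}_t$ as $(\Sigma^{1/2}B_t)^i-t\Sigma_{ii}/2$. Since $|Q^{ii}_t-t\Sigma_{ii}|\le\sigma^2\Delta$,
\[
\max_i\sup_{t\le1}|\log X^i_t-\log X^{\Sigma,i}_t|\le\sigma\Gamma\sqrt{\Delta\ell(\Delta)}+\sigma^2\Delta/2 .
\]
The upper bound follows from the Cauchy--Schwarz inequality.

For the converse, let $b(0)=0$, and let $b$ have slope $0$ on the intervals $[2k\varepsilon,(2k+1)\varepsilon]$ and slope $2$ elsewhere. Take $L_t=W_{b(t)}$ for a Brownian motion $W$ in $\R^d$, so that $\Delta=\varepsilon$. Let $\Phi(x)$ be half of the largest absolute increment of a coordinate of $x$ over one of the flat intervals contained in $[0,1]$. There are $J\ge1/(3\varepsilon)$ such intervals. Then $\Phi(\log X)=0$, whereas $2\Phi(\log X^\Sigma)$ is the largest modulus of $dJ$ independent normal variables of variance $\varepsilon$. Its mean is at least $c\sqrt{\varepsilon\log(2dJ)}$, which is of the stated order.
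\end{proof}

\subsection{Extension to discrete time}

For martingales in $\R^d$ with stationary increments, Cuny, Dedecker and Merlev\`ede \cite{CDM} prove an almost sure invariance principle whose best rate is $n^{1/3}$, up to logarithms. In the fixed-time couplings of \cite{CMU,FKS}, moments of the covariance discrepancy likewise enter with exponent $1/3$. Faster rates are known under further structure, such as for weakly dependent stationary functions of independent variables \cite{LW}. Theorem~\ref{thm:scalar} gives the exponents of the scalar embedding for general martingales.

\begin{theorem}\label{thm:strassen}
Let $(S_n)$ be a square-integrable martingale in $\R^d$ with differences $D_n$, and let $V_n=\sum_{k\le n}\E[D_kD_k^\top|\F_{k-1}]$. Suppose that $0<\delta_n\uparrow\infty$, that $1\le p\le2$, and that
\[
\sum_n\delta_n^{-p}\,\E|D_n|^{2p}<\infty,\qquad\|V_n-nI\|=O(\delta_n)\quad\text{almost surely}.
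\]
Then on an extension there is a Brownian motion $B$ such that, almost surely,
\[
|S_n-B_n|=O\bigl(\sqrt{\delta_n\log n}\bigr).
\]
\end{theorem}

\begin{proof}
By the transfer theorem \cite[Theorem~6.10]{Ka} we may work with a copy of $S$. Apply Lemma~\ref{lem:interp} to $\zeta_n=(S_n,V_{n+1})$, and let $A=\qv L$. Then $A_n-V_n$ is a martingale. By the Burkholder--Davis--Gundy and Doob inequalities, its differences have $p$th moments at most $C\,\E|D_n|^{2p}$. The sum of these differences, weighted by $\delta_n^{-1}$, is therefore bounded in $L^p$ and converges almost surely. Kronecker's lemma gives $A_n-V_n=o(\delta_n)$, and hence $\|A_n-nI\|=O(\delta_n)$.

Take $B$ and $T$ from Theorem~\ref{thm:scalar}. Then $T_n-n$ and $T_nI-A_n$ are both $O(\delta_n)$. By Theorem~\ref{thm:scalar}(ii) and the Borel--Cantelli lemma, $|B^i_{T_n}-S^i_n|^2\le4(T_n-A^{ii}_n)\log n$ for each $i$ and all large $n$. Another application of the Borel--Cantelli lemma shows that, for each integer $K$,
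\[
\sup_{|v-n|\le K\delta_n}|B_v-B_n|=O\bigl(\sqrt{\delta_n\log n}\bigr).
\]
The two estimates together give the result.
\end{proof}

\begin{example}
If $\sup_n\E|D_n|^4<\infty$ and $V_n-nI=O(\sqrt n\log n)$, then we may take $p=2$ and $\delta_n=\sqrt n\log(n+1)$. The error is $O(n^{1/4}\log n)$ in every dimension. Neither stationarity nor a lower bound on the individual conditional covariances is required.
\end{example}

\end{document}
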